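\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\newtheorem{cor}[propn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
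\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Riemannian foliations of compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Riemannian foliations on two large classes of simply connected compact symmetric spaces, in arbitrary rank and with no assumption on the leaves. If the Euler characteristic is non-zero, every Riemannian foliation is a product of trivial foliations and twistor fibrations. If the space has maximal rank, every singular Riemannian foliation is homogeneous. Together with the known case of spheres, this determines the Riemannian foliations of all such spaces with simple isometry group, apart from two series and $E_6/F_4$.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a symmetric space is to find all the ways of decomposing it into locally equidistant submanifolds, that is, to classify its Riemannian foliations. For round spheres the answer is due to Gromoll--Grove \cite{gg}, Wilking \cite{wilking} and Lytchak--Wilking \cite{lw}. The other compact spaces of rank one are treated by Radeschi--Scoffone--Wiemeler \cite{rsw}. In higher rank the problem contains Grove's question on Riemannian submersions from compact Lie groups \cite[Problem 5.4]{grove}. Here the available classifications make a geometric assumption: that the foliation is polar \cite{christ,lytchak}, or that its leaves are totally geodesic \cite{speranca} or complex \cite{mn}.

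In this paper no such assumption is made. Throughout, $M=G/K$ is a simply connected compact symmetric space and $G$ is the identity component of its isometry group. A foliation is \emph{trivial} if it has one leaf or if its leaves are points. It is \emph{homogeneous} if its leaves are the orbits of a connected, not necessarily closed, Lie subgroup of $G$.

Two families of inhomogeneous examples are the twistor fibrations
\begin{equation}\label{twistor}
\C P^{2n+1}\longrightarrow \mathbb{H}P^n,\qquad SO_{2n+2}/U_{n+1}\longrightarrow \mathbb{S}^{2n}.
\end{equation}
Murphy and Nagy \cite[Theorem 1.2(i)]{mn} proved that these are the only non-trivial Riemannian foliations \emph{with complex leaves} on irreducible compact Hermitian symmetric spaces, even locally. Our first result shows that, globally, neither the complex leaves nor the Hermitian structure need be assumed.

\begin{thm}\label{t1}
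Let $\F$ be a Riemannian foliation of a simply connected compact symmetric space $M$. Assume that $\chi(M)\neq0$ or, more generally, that the leaves are compact with non-zero Euler characteristic. Then $\F$ is a product of foliations of the irreducible factors of $M$, each of which is either trivial or congruent to one of the twistor fibrations \eqref{twistor}.
\end{thm}

The condition $\chi(M)\neq0$ means $\rank G=\rank K$. It holds for all Hermitian and all quaternionic-K\"ahler symmetric spaces of compact type, and for ten of the twelve exceptional spaces with $G$ simple. For instance, a complex or quaternionic Grassmannian of rank at least two has no non-trivial Riemannian foliation.

Our second result concerns spaces of \emph{maximal rank}, those with $\rank M=\rank G$. They are the products of the spaces
\[
SU_n/SO_n,\quad Sp_n/U_n,\quad SO_{2n}/(SO_n\times SO_n),\quad SO_{2n+1}/(SO_n\times SO_{n+1})
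\]
and of the five exceptional spaces of Cartan types $G$, $FI$, $EI$, $EV$, $EVIII$. For these we can also allow singular leaves.

\begin{thm}\label{t2}
Every singular Riemannian foliation of a simply connected compact symmetric space of maximal rank is homogeneous.
\end{thm}

There is no restriction on the codimension, and the leaves need not be closed. By contrast, round spheres carry a wealth of inhomogeneous singular Riemannian foliations \cite{radeschi}. For regular foliations Theorem \ref{t2} gives an explicit list.

\begin{cor}\label{c1}
Let $M$ be irreducible and of maximal rank. Its non-trivial Riemannian foliations are exactly the orbit foliations of the groups $\exp\fl$, where $\fl\neq0$ is an abelian subalgebra of $\fg$ in which no non-zero element is $G$-conjugate to its negative. In particular the leaves have dimension at most $\rank G-\rank K$.
\end{cor}

Both proofs compare focal points at different points of a leaf. For Theorem \ref{t1} we observe that a focal point of a leaf which is not at a conjugate distance of $M$ produces a nowhere vanishing vector field on the leaf. From this we show that, on an irreducible factor, all horizontal vectors point in the direction of a longest root. It then follows that $M$ is Hermitian and the leaves are complex, so that \cite{mn} applies.

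For Theorem \ref{t2} we collect the focal distances into a determinant defined on a maximal flat. The constancy of focal data along leaves is a classical tool, see \cite{gg,gw}. A related recent result is that of Lin--Mendes--Radeschi \cite{lmr}, who prove that manifold submetries of compact normal homogeneous spaces have basic mean curvature and are algebraic. The new point is an algebraic finiteness lemma: when all root spaces are lines, the determinant determines a Lagrangian space of Jacobi fields up to finitely many choices. Consequently, transport along a leaf agrees with the action of isometries.

\begin{rem}
The irreducible spaces covered neither by these results nor by the classification for spheres are the simple groups of rank at least two, the spaces $SU_{2n}/Sp_n$ with $n\geq3$, $E_6/F_4$, and $SO_{p+q}/(SO_p\times SO_q)$ with $3\leq p<q$ both odd. On these we classify only the foliations allowed by the second hypothesis of Theorem \ref{t1}. Further inhomogeneous examples do occur there, such as the fibration $SU_{2n}/Sp_n\to\mathbb{S}^{4n-3}$ used by Kerin--Shankar \cite{ks}.
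\end{rem}

\section{Preliminaries}\label{prel}

We use \cite{helgason} for symmetric spaces. Give $\fg$ the invariant inner product inducing the metric, and identify each $T_xM$ with the orthogonal complement of the isotropy algebra at $x$. This defines an equivariant map $\mu:TM\to\fg$.

Given $X\in T_xM$, choose a maximal abelian subspace $\fa\subset T_xM$ containing $X$. Let $\Delta\subset\fa$ be the restricted root system, with positive roots chosen so that $X$ is dominant. We write $\alpha(a)=\langle\alpha,a\rangle$ and $\alpha^\vee=2\alpha/|\alpha|^2$. Then $T_xM=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$, and the Jacobi operator $R_X$ equals $\alpha(X)^2$ on $\fp_\alpha$. Its kernel splits orthogonally as
\[
\fz_X=\fc_X\oplus\fs_X,\qquad \fc_X=\{a\in\fa:\ \alpha(a)=0\text{ whenever }\alpha(X)=0\}.
\]
The \emph{type} $\tau(X)$ is the element of a fixed closed Weyl chamber conjugate to $X$. For a root $\alpha$ and a unit vector $Y\in\fp_\alpha$ there is a one-parameter group $k_\varphi$ in the isotropy group which fixes $\fa\cap\alpha^\perp$ and rotates the plane spanned by $\alpha$ and $Y$ through the angle $\varphi$. We call it a \emph{rotation associated with $\alpha$}. On $\fa$ the element $k_\pi$ is the reflection in $\alpha$.

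Let $\Pol$ be the algebra of $G$-invariant functions on $TM$ which are polynomial on the fibres. They are parallel and they separate types. Denote by $P'(X)$ and $P''(X)$ the fibrewise gradient and Hessian of $P\in\Pol$. By Chevalley's restriction theorem, every jet at $X$ on $\fa$ which is invariant under the stabiliser of $X$ in the Weyl group is the jet of some $P$. This and the equivariance of $P'$ give
\begin{equation}\label{grad}
\{P'(X):P\in\Pol\}=\fc_X,\qquad P''(X)|_{\fp_\alpha}=\frac{\alpha(P'(X))}{\alpha(X)}\quad\text{if }\alpha(X)\neq0 .
\end{equation}
Taking the $2$-jet $\frac12|a-X|^2$ shows that the orthogonal projection onto $\fz_X$ is one of the operators $P''(X)$.

Identify $T_X(TM)$ with the space $\Jac_X$ of Jacobi fields along the geodesic $\gamma_X$. These are always written in a parallel frame. The symplectic form is $\omega(J_1,J_2)=\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$, and a superscript $\omega$ denotes the symplectic complement. We regard $\fz_X\subset\Jac_X$ as the space of parallel Jacobi fields. Then $\fz_X^\omega$ consists of the bounded Jacobi fields, which are exactly the restrictions $\xi_X$ of the Killing fields $\xi\in\fg$. With $f_\xi=\langle\mu,\xi\rangle$ we have
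\begin{equation}\label{ham}
df_\xi(J)=\omega(J,\xi_X),\qquad dP(J)=\omega(J,P'(X)),\qquad \ker d\mu_X=\fz_X .
\end{equation}

Now let $\F$ be a singular Riemannian foliation of $M$ with more than one leaf. Over the regular stratum let $\V$ be its tangent distribution and $\Hor=\V^\perp$. Let $A$ and $T$ be the O'Neill tensors, so that $A_XY=(\nabla_XY)^{\V}$ and $T_VX=(\nabla_VX)^{\V}$ for horizontal $X,Y$ and vertical $V$.

We also view $\Hor$ as a submanifold of $TM$. If $\pi$ is a local Riemannian submersion onto $B$ defining $\F$, then $\Hor$ corresponds to $\pi^*T^*B$. It is therefore coisotropic, and its \emph{characteristic leaves} are locally the fibres of $d\pi:\Hor\to TB$. These are the graphs of basic normal fields along the leaves of $\F$. Their tangent spaces
\[
W_X=(T_X\Hor)^\omega
\]
consist of the \emph{holonomy fields}, the vertical solutions of $J'=A_{\gamma'}J+T_J\gamma'$; see \cite{gw}. Evaluation $W_X\to\V_x$ is an isomorphism. Since horizontal geodesics stay horizontal, $W_X$ is the same space of Jacobi fields at all regular times of $\gamma_X$. We need two further standard facts, for which see \cite[Section 4]{lt} and \cite{at}.
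\begin{itemize}
\item[(F1)] For $X\in\Hor$ and every $t\in\R$, the tangent space of the leaf through $\gamma_X(t)$ is $\{J(t):J\in W_X\}$. The singular times form a closed discrete set.
\item[(F2)] If $X$ and $Y$ lie in the same characteristic leaf, then $\gamma_X(t)$ and $\gamma_Y(t)$ lie in the same leaf of $\F$ for every $t\in\R$.
\end{itemize}

For Riemannian submersions from compact Lie groups, the first assertion of the next lemma is due to Tapp \cite{tapp}.

\begin{lemma}\label{bounded}
Holonomy fields are bounded; equivalently $\fz_X\subset T_X\Hor$ for all $X\in\Hor$. Hence the type is constant on characteristic leaves, and
\[
W_X=\{\xi_X:\xi\in\fu_X\},\qquad\text{where }\ \fu_X:=\big(d\mu(T_X\Hor)\big)^\perp\subset\fg .
\]
\end{lemma}
\begin{proof}
Choose $t_n\to\infty$ with $g_n=\exp(t_nX)\to1$. Then $\gamma_X'(t_n)=g_nX\to X$, so the spaces $g_n^{-1}W_{g_nX}=\{J(\cdot+t_n):J\in W_X\}$ converge to $W_X$. Any $J\in W_X$ is the sum of a bounded field and a field $tu$ with $u\in\fz_X$. As $J(\cdot+t_n)/t_n\to u$, we get $u\in W_X$. But $W_X$ is isotropic, so $|u|^2=\omega(J,u)=0$. The other statements follow from \eqref{ham}.
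\end{proof}

Call $X\in\Hor$ \emph{generic} if $\dim\fc_Y$ is constant for $Y\in\Hor$ near $X$. By lower semicontinuity, generic vectors are open and dense. If $Y\in\fa$ is near $X$ then $\fc_Y\supset\fc_X$, with equality only for $Y\in\fc_X$. So near a generic $X$ the manifold $\Hor$ lies in the manifold $\Sigma$ swept out under $G$ by a neighbourhood of $X$ in $\fc_X$. Since $T_X\Sigma=\fs_X^\omega$, we obtain
\begin{equation}\label{svert}
\fs_X\subset W_X,\quad\text{and in particular}\quad\fs_X\subset\V_x .
\end{equation}
Near $X$ the restrictions of $\mu$ to $\Hor$ and to $\Sigma$ have constant rank and the same kernel, hence locally the same fibre through $X$. Thus, for generic $X$,
\begin{equation}\label{flat}
\exp(a)X\in\Hor\quad\text{for all small }a\in\fa .
\end{equation}

\begin{lemma}\label{riccati}
Let $\F$ be regular, let $X\in\Hor$, and let $E$ be a parallel vertical subbundle along $\gamma_X$. If $W_X$ contains a space of $E$-valued fields of dimension $\rank E$, then $R_XE=0$.
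\end{lemma}
\begin{proof}
These fields span $E$ at all times. So $R_X$ preserves $E$, and $J'=SJ$ for a symmetric operator $S(t)$ on $E$ with $S'+S^2+R_X=0$ on all of $\R$. The inequality $(\tr S)'\leq-(\tr S)^2/\rank E$ forces $\tr S\equiv0$. Then $\tr S^2+\tr R_X|_E=0$, and $R_X\geq0$.
\end{proof}

\section{Reduction results}\label{red}

In this section and the next, $\F$ is a Riemannian foliation whose leaves are compact with non-zero Euler characteristic. This is automatic when $\chi(M)\neq0$. Indeed, Caramello and T\"oben \cite[Theorem 9.1]{ct} show that a Riemannian foliation of a closed simply connected manifold with non-zero Euler characteristic has closed leaves. The leaf space is then an orbifold. The \emph{principal} leaves, those without holonomy, fill an open dense set and finitely cover all other leaves, and $\chi(M)$ is a rational multiple of their Euler characteristic.

\begin{lemma}\label{gradient}
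For $X\in\Hor_x$ and $P\in\Pol$ we have $P'(X)\in\Hor_x$. Hence $P''(X)$ preserves $\Hor_x$ and $\V_x$. For $Y\in\Hor_x$ and $V\in\V_x$,
\begin{equation}\label{deriv}
\begin{gathered}
A_YP'(X)=P''(X)A_YX,\qquad T_VP'(X)=P''(X)T_VX,\\ A_XP''(X)Y=P''(X)A_XY .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
By continuity we may assume that the leaf $L$ through $x$ is principal. Then horizontal vectors at $x$ extend to basic fields on all of $L$. By Lemma \ref{bounded}, $P(X+\varepsilon Y)$ is constant along $L$ for basic $X,Y$. Hence so is $\langle P'(X),Y\rangle$, and the horizontal part of $P'(X)$ has constant length. Since $|P'|^2\in\Pol$, the vertical part has constant length too. It vanishes because $\chi(L)\neq0$.

For the first two identities, extend $X$ horizontally and take vertical parts in $\nabla(P'(X))=P''(X)\nabla X$. For the third, use that $P''(\gamma_X')$ is parallel along $\gamma_X$.
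\end{proof}

\begin{propn}\label{split}
$\F$ is a product of Riemannian foliations of the irreducible factors $M_i$ of $M$.
\end{propn}
\begin{proof}
The squared length of the component in $TM_i$ belongs to $\Pol$. By Lemma \ref{gradient}, $\Hor=\bigoplus\Hor_i$ with $\Hor_i=\Hor\cap TM_i$. These spaces have constant dimension, because their dimensions are upper semicontinuous with constant sum. If $X$ is a section of $\Hor_i$ and $u\in TM_j$ with $j\neq i$, then $u\in\fz_X\subset T_X\Hor$. This means that $\nabla_uX$ is horizontal. So $\Hor_i$ is parallel along the other factors, that is, pulled back from $M_i$.
\end{proof}

The leaves in each factor are again compact with non-zero Euler characteristic. \emph{Until the end of Section \ref{proof1} we assume that $M$ is irreducible and $\F$ is non-trivial.} Let $r$ be the maximum of $\dim\fc_X$ over $X\in\Hor$, and call $X$ \emph{maximal} if it attains this value. Maximal vectors are generic, and they form an open set invariant under the geodesic flow. By \eqref{grad} they form a Zariski open subset of each $\Hor_x$.

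\begin{lemma}\label{Anonzero}
There is a maximal vector $X$ with $A_X\neq0$.
\end{lemma}
\begin{proof}
Otherwise $\V$ is parallel along $\gamma_X$ for every maximal $X$, and Lemma \ref{riccati} gives $[X,\V_x]=0$. Thus $[\Hor_x,\V_x]=0$ at some point $x$. The isotropy algebra is then $[\Hor_x,\Hor_x]+[\V_x,\V_x]$, and it preserves $\Hor_x$. This contradicts irreducibility.
\end{proof}

Fix a maximal $X$ at a point $x$ of a principal leaf $L$, and drop the subscript from $\fc_X,\fs_X,\fz_X$. By a \emph{line} we mean a line in $\fc$ spanned by the orthogonal projection of a root. For a line $\ell$ let $\Delta_\ell$ be the set of roots with $\alpha(X)>0$ which project into $\ell$. Put
\[
\fp_\ell=\bigoplus_{\alpha\in\Delta_\ell}\fp_\alpha,\qquad\Hor_\ell=\Hor_x\cap\fp_\ell,\qquad\V_\ell=\V_x\cap\fp_\ell .
\]
For $Z\in\fc$ the quotient $\ell(Z):=\alpha(Z)/\alpha(X)$ does not depend on $\alpha\in\Delta_\ell$. By \eqref{grad}, the spaces $\fp_\ell$ are the joint eigenspaces of the operators $P''(X)$ on $\fz^\perp$. Lemma \ref{gradient} and \eqref{svert} therefore give
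\begin{equation}\label{decomp}
\Hor_x=\fc\oplus\bigoplus_\ell\Hor_\ell,\qquad\V_x=\fs\oplus\bigoplus_\ell\V_\ell .
\end{equation}
From \eqref{deriv} and the skew-symmetry of $A$ we get
\begin{equation}\label{Aflat}
A_Z\fc=0,\qquad A_ZY=\ell(Z)A_XY\in\V_\ell\qquad(Z\in\fc,\ Y\in\Hor_\ell).
\end{equation}
Also by \eqref{deriv}, the product of the symmetric operators $P''(X)$ and $V\mapsto T_VX$ on $\V_x$ is symmetric. So they commute, and $V\mapsto T_VX$ preserves each $\V_\ell$.

\begin{propn}\label{top}
Let $\theta\in\Delta_\ell$ maximise $\theta(X)$. Then $\fp_\theta\subset\Hor_x$ and $\theta\in\fc$. Every other root in $\Delta_\ell$ projects to $\theta/2$.
\end{propn}
\begin{proof}
Recall that $J$ is an $L$-Jacobi field if $J(0)\in\V_x$ and $J'(0)-T_{J(0)}X\in\Hor_x$. Put $t_0=\pi/\theta(X)$. We claim that a non-zero $L$-Jacobi field $J$ with values in $\fp_\ell$ has no zero in $(0,t_0)$.

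Suppose $J(t_1)=0$ with $t_1>0$. The holonomy field with initial value $J(0)$ has values in $\fp_\ell$. Subtracting it from $J$ leaves the Jacobi field $J_Y$ with $J_Y(0)=0$ and $J_Y'(0)=Y$, for some $Y\in\Hor_\ell$. The vector $J_Y(t_1)$ is vertical, and $Y\neq0$ because non-zero holonomy fields never vanish.

Extend $X$ and $Y$ to basic fields on $L$. Each of the maps
\[
\Phi_\varepsilon:L\to M,\qquad y\mapsto\exp_y\big(t_1(X_y+\varepsilon Y_y)\big)
\]
is a local diffeomorphism onto a leaf. So the horizontal part of $\partial_\varepsilon\Phi_\varepsilon(y)|_{\varepsilon=0}=J_{Y_y}(t_1)$ has length independent of $y$, and therefore vanishes. Hence $y\mapsto(d\Phi_0)^{-1}J_{Y_y}(t_1)$ is a vector field on $L$. As $\chi(L)\neq0$, it has a zero $y$.

The restriction of $P''(X)$ to $\Hor$ is the Hessian of $P|_{\Hor}$, so it is constant in a basic frame along $L$. Thus $Y_y$ has the same eigenvalues under all $P''(X_y)$ as $Y$ has under $P''(X)$. An element of $G$ taking $X_y$ to $X$ therefore takes $Y_y$ into $\fp_\ell$. Now $J_{Y_y}(t_1)=0$ forces $\sin(\alpha(X)t_1)=0$ for some $\alpha\in\Delta_\ell$. So $t_1\geq t_0$, proving the claim.

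By the claim, the index form of $L$ is positive semidefinite on the $\fp_\ell$-valued fields on $[0,t_0]$ which are vertical at $0$ and vanish at $t_0$. For $Y\in\fp_\theta$ it takes the value zero on $\sin(\theta(X)t)Y$. This field is thus in the null space, so it is an $L$-Jacobi field. That is, $Y\in\Hor_x$.

Take $Y\in\fp_\theta$ of unit length. A rotation associated with $\theta$ carries the horizontal vector $X+\varepsilon Y$ to $X+\delta\theta$, with $\delta>0$ small. Since $X$ is generic, $\theta\in\fc$. In particular $\theta$ is unique. Any other $\alpha\in\Delta_\ell$ projects to $c\theta$ with $0<c<1$, and $2c=\langle\alpha,\theta^\vee\rangle$ is an integer.
\end{proof}

\begin{propn}\label{rankone}
We have $r=1$.
\end{propn}
\begin{proof}
Suppose $r\geq2$. We show that $A_X=0$. By continuity this then holds for all maximal vectors, against Lemma \ref{Anonzero}.

Write $\theta_\ell$ for the root in Proposition \ref{top}, and call $\ell$ \emph{double} if $\Delta_\ell\neq\{\theta_\ell\}$. If $\ell$ is not double then $\V_\ell=0$. If $\ell$ is double, then $\theta_\ell$ is twice the projection of a root, so $\langle\theta_\ell,\theta_m^\vee\rangle$ is even for every line $m$. As $\langle\theta_\ell,\theta_m^\vee\rangle\langle\theta_m,\theta_\ell^\vee\rangle<4$ for $m\neq\ell$, distinct double lines are orthogonal.

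Fix a double line $\ell$ and let $\Hor'$ be the kernel of $A_{\theta_\ell}:\Hor_x\to\V_x$. By \eqref{Aflat} it contains $\fc$ and all $\Hor_m$ with $m\neq\ell$, and it suffices to show that it contains $\Hor_\ell$. By \eqref{deriv}, $\Hor'$ is mapped into itself by every $P'$. It is therefore invariant under $P''(Y)$ for all $Y\in\Hor'$.

The roots not orthogonal to $\theta_\ell$ span a subspace invariant under the Weyl group, hence all of $\fa$. Since $r\geq2$, there is a line $m\neq\ell$ not orthogonal to $\ell$. Let $k_\varphi$ be a rotation associated with $\theta_m$. Then $k_\varphi X\in\fc\oplus\fp_{\theta_m}\subset\Hor'$. So $\Hor'$ is the direct sum of its intersections with $k_\varphi\fz$ and with the spaces $k_\varphi\fp_n$, where $n$ runs over the lines. The dimensions of these intersections are upper semicontinuous in $\varphi$ with constant sum, hence constant.

Finally $k_\pi\fp_\ell=\fp_{\ell'}$, where $\ell'\neq\ell$ is the image of $\ell$ under the reflection in $\theta_m$. The same argument applies to $\Hor_x$ in place of $\Hor'$, and therefore
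\[
\dim(\Hor'\cap\fp_\ell)=\dim(\Hor'\cap\fp_{\ell'})=\dim\Hor_{\ell'}=\dim\Hor_\ell .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{proof1}

Let $\theta$ be the highest root, and scale the metric so that $|\theta|=2$. By Propositions \ref{top} and \ref{rankone} and continuity, every unit horizontal vector $X$ is conjugate to $\theta/2$. The non-zero eigenvalues of $R_X$ are $4$, on a space $\fp_\theta(X)$, and $1$, on a space $\fp_1(X)$. By \eqref{decomp},
\[
\Hor_x=\R X\oplus\fp_\theta(X)\oplus\big(\Hor_x\cap\fp_1(X)\big).
\]
The last summand is non-zero. Otherwise $\Hor$ would be parallel along horizontal geodesics, contradicting Lemma \ref{Anonzero}.

Since $R_X\Hor_x\subset\Hor_x$ for all $X\in\Hor_x$, polarisation and the Bianchi identity show that $\Hor_x$ is a Lie triple system. Its curvature is positive and non-constant. So it is that of a complex, quaternionic or octonionic projective space of dimension at least two. Accordingly $m_\theta=\dim\fp_\theta$ is $1$, $3$ or $7$. We treat these cases using the table of restricted roots and multiplicities in \cite[Chapter X]{helgason}.

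\smallskip
\noindent\emph{The case $m_\theta=7$.} Here $M$ is $\mathbb{S}^8$ or the Cayley plane, while $\Hor$ has rank $16$. This is impossible for a non-trivial foliation.

\smallskip
\noindent\emph{The case $m_\theta=3$.} Here $M$ is a quaternionic Grassmannian. Thus $TM=\Hom_{\mathbb{H}}(E,E^\perp)$ for the tautological bundle $E$, and the Levi-Civita connection is induced by connections on $E$ and $E^\perp$. The multiples of conjugates of $\theta$ are the maps of rank one. The space $\R X\oplus\fp_\theta(X)$ consists of $0$ and the maps with the same kernel and image as $X$.

In a real vector space of maps of rank at most one, the non-zero elements share their kernel or share their image. After exchanging $E$ and $E^\perp$ if necessary, we therefore have $\Hor=\Hom_{\mathbb{H}}(D,Q)$, for a quaternionic line subbundle $D\subset E$ and a subbundle $Q\subset E^\perp$. The second fundamental forms of $Q$ and $D$ give
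\[
A_XY=b(X)\circ Y+Y\circ c(X),
\]
with quaternionic linear maps $b(X):Q\to E^\perp\ominus Q$ and $c(X):E\ominus D\to D$. The two terms lie in different summands of $TM$. So $A_XX=0$ gives $X\circ c(X)=0$, and hence $c=0$.

Consequently $A_X(Yq)=(A_XY)q$ for all $q\in\operatorname{End}_{\mathbb{H}}(D)\cong\mathbb{H}$. By skew-symmetry the same holds in the first argument. Then $A_{Xp}(Yq)$ equals both $(A_XY)pq$ and $(A_XY)qp$. Thus $A=0$, contradicting Lemma \ref{Anonzero}.

\smallskip
\noindent\emph{The case $m_\theta=1$.} The unit sphere bundle of $\Hor$ is simply connected, since $\Hor$ has rank at least four. So the line bundle $X\mapsto\fp_\theta(X)$ over it is orientable. Let $\alpha$ be any root. All non-zero horizontal vectors are generic and $\Hor$ is closed, so by \eqref{flat} the loop $t\mapsto\exp(t\alpha^\vee)X$, $0\leq t\leq\pi$, stays in $\Hor$. The element $\exp(\pi\alpha^\vee)$ acts on $\fp_\theta(X)$ by $(-1)^{\langle\theta,\alpha^\vee\rangle}$. Hence $\langle\theta,\alpha^\vee\rangle$ is even for every root $\alpha$, which means that $\Delta$ has type $C_n$ or $BC_n$.

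The spaces with such a root system and $m_\theta=1$ are the irreducible Hermitian symmetric spaces. For these $\fp_\theta(X)=\R IX$, where $I$ is the complex structure. So $\Hor$ is $I$-invariant and the leaves are complex. By the theorem of Murphy and Nagy quoted in the Introduction, $\F$ is one of the fibrations \eqref{twistor}. Together with Proposition \ref{split} this proves Theorem \ref{t1}.\qed

\section{Proof of Theorem \ref{t2}}

Now let $M$ have maximal rank. Then $\fa$ is a Cartan subalgebra of $\fg$, the root system $\Delta$ is reduced, and every $\fp_\alpha$ is a line. Let $\F$ be a singular Riemannian foliation with more than one leaf. Only Section \ref{prel} will be used.

\subsection{A finiteness lemma}

\begin{lemma}\label{finite}
Let $\beta_0,\dots,\beta_N$ be distinct positive roots of a reduced root system in a Euclidean space $\mathbb{E}$. For a complex symmetric matrix $U$ of size $N+1$ put
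\[
D_U=\det\big(1-\diag(e^{\beta_0},\dots,e^{\beta_N})\,U\big),
\]
a function on $\mathbb{E}\otimes\C$. Then the map $U\mapsto D_U$ has finite fibres.
\end{lemma}
\begin{proof}
Let $a\in\mathbb{E}\otimes\C$ act on matrices by $U_{jk}\mapsto e^{(\beta_j+\beta_k)(a)/2}U_{jk}$. This translates $D_U$ by $a$. Fix $a_0$ on which all $\beta_j$ take positive integer values, and give $e^\beta$ the degree $\beta(a_0)$. The coefficients of $D_U-1$ are then weighted homogeneous polynomials in the $U_{jk}$, for the positive weights $(\beta_j+\beta_k)(a_0)$. Such a polynomial map is finite as soon as it vanishes only at the origin. So it suffices to show that $D_U=1$ implies $U=0$.

Suppose $D_U=1$ and $U\neq0$. The vectors $\beta_j+\beta_k$ with $U_{jk}\neq0$ generate a pointed polyhedral cone. Let $\eta$ span an extremal ray. Choose $a\in\mathbb{E}$ orthogonal to $\eta$ and negative on the rest of the cone. Acting by $ta$ and letting $t\to\infty$, we may assume that $U_{jk}=0$ unless $\beta_j+\beta_k\in\R\eta$.

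For $\nu\in\mathbb{E}/\R\eta$ let $C_\nu$ be the set of $j$ such that $\beta_j$ has class $\nu$. Then $U$ is block diagonal, with blocks indexed by $C_0$ and by the sets $C_\nu\cup C_{-\nu}$. The corresponding factors of $D_U$ have constant term $1$ and all their other terms have positive degree. Since their product is $1$, each of them is $1$. The set $C_0$ has at most one element, so its block vanishes.

For $\nu\neq0$ the block is $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$, where $B$ has size $|C_\nu|\times|C_{-\nu}|$. The roots $\beta_j$, $j\in C_\nu$, and $-\beta_k$, $k\in C_{-\nu}$, are distinct and lie on one affine line. An affine line contains at most four roots. Indeed, an irreducible component has at most two root lengths, and a line through roots of two different components contains no third root. Hence $|C_\nu|+|C_{-\nu}|\leq4$.

Write $x_j$ and $y_k$ for the exponentials belonging to $C_\nu$ and $C_{-\nu}$. If $B$ has one row or one column, the factor is $1-\sum B_{jk}^2x_jy_k$. The exponentials in this sum are distinct, so $B=0$. Otherwise $B$ is a $2\times2$ matrix and the factor is
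\[
1-\sum_{j,k}B_{jk}^2x_jy_k+(\det B)^2x_1x_2y_1y_2 .
\]
As $\eta(a_0)>0$, we may arrange that $\deg x_1<\deg x_2$ and $\deg y_1<\deg y_2$. Each of $x_1y_1$, $x_2y_2$ and $x_1x_2y_1y_2$ is then the only term of its degree. So $B_{11}=B_{22}=\det B=0$, whence $B_{12}B_{21}=0$. At most one non-constant term remains, and it must vanish too. Thus $U=0$, a contradiction.
\end{proof}

\subsection{The focal determinant}

The type map $\tau$ is smooth near generic vectors. Let $\Hor^*$ be the set of generic vectors near which $\tau|_{\Hor}$ has constant rank. It is open and dense. By Lemma \ref{bounded} it is a union of characteristic leaves.

For $X\in\Hor^*$ let $\fb_X\subset\fc_X$ be the space of $\fz_X$-components of the vectors $J'(0)$, $J\in T_X\Hor$. It contains $X$, and by definition
\begin{equation}\label{Wz}
W_X\cap\fz_X=\fz_X\ominus\fb_X .
\end{equation}
Take the chamber of $\fa$ containing $X$ as the target of $\tau$. Then $\tau$ maps a neighbourhood of $X$ in $\Hor$ submersively onto a submanifold with tangent space $\fb_X$ at $X$. In particular
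\begin{equation}\label{bequi}
\fb_{gX}=g\,\fb_X\quad\text{whenever $g\in G$ and $gX\in\Hor$ is near $X$.}
\end{equation}

Call $X\in\Hor^*$ \emph{good} if every element $\lambda$ of the root lattice with $\lambda(X)=0$ vanishes on $\fb_X$. This holds whenever $X$ avoids the boundaries of the countably many closed sets $\{\lambda\circ\tau=0\}\subset\Hor$. So good vectors are dense, by Baire's theorem.

Fix a good $X$, drop the subscripts, and choose a unit vector $e\in\fb$. Put $\fz'=\fz\ominus\R e$. Let $\alpha_1,\dots,\alpha_N$ be the roots which are positive on $X$, and choose unit vectors $e_j\in\fp_{\alpha_j}$. Any Lagrangian subspace $\Lambda\subset\Jac_X$ containing $\fz'$ has the form $\fz'\oplus\Lambda'$, where $\Lambda'$ consists of fields
\[
J(t)=\re\big(w_0(1+it)\big)\,e+\sum_{j=1}^N\alpha_j(X)^{-1/2}\re\big(w_je^{i\alpha_j(X)t}\big)\,e_j,\qquad w\in\C^{N+1}.
\]
In these coordinates $\omega(w,w')=\im\sum\overline{w}_jw_j'$. Hence $\Lambda'=\{w:w=-U\overline{w}\}$ for a unique symmetric unitary matrix $U$. We define
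\[
F_\Lambda(t,a)=(1-it)\det\Big(1-\diag\Big(\frac{1+it}{1-it},e^{2i\alpha_1(a)},\dots,e^{2i\alpha_N(a)}\Big)U\Big).
\]
This is an entire function of $(t,a)\in\C\times(\fa\otimes\C)$, affine in $t$. It has the following properties.
\begin{itemize}
\item[(a)] For real $(t,a)$, the function $e^{-i\sum\alpha_j(a)}F_\Lambda(t,a)$ is a non-zero constant multiple of the determinant of the map
\[
\Lambda'\to\R^{N+1},\qquad w\mapsto\re\big(w_0(1+it),w_1e^{i\alpha_1(a)},\dots,w_Ne^{i\alpha_N(a)}\big).
\]
\item[(b)] The zeros of $t\mapsto F_\Lambda(t,tX)$ are real. They are the times at which a non-zero element of $\Lambda$ vanishes.
\item[(c)] As $u\to+\infty$, the coefficients of $t\mapsto F_\Lambda(t,a+iuX)$ converge exponentially fast to those of $p_\Lambda(t)=(1-it)-U_{00}(1+it)$. We have $p_\Lambda(i)=2$, and $p_\Lambda$ is constant if and only if $e\in\Lambda$.
\item[(d)] Only finitely many $\Lambda$ have a given function $F_\Lambda$.
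\end{itemize}
For (a), note that $2\re(Dw)=(\overline{D}-DU)\overline{w}$ for diagonal $D$ and $w\in\Lambda'$. For (b), when $\im t>0$ and $a=tX$ the diagonal matrix defining $F_\Lambda$ is a strict contraction, so there is no zero. By (a) the zero set is symmetric under conjugation. In (c), $p_\Lambda$ is constant exactly when $U_{00}=-1$, which by unitarity means $e\in\Lambda$. Finally (d) is Lemma \ref{finite} for the root system $A_1\times\Delta$.

\subsection{Comparing transport with isometries}

\begin{propn}\label{rigid}
Let $\Lambda\subset\Jac_X$ be a Lagrangian subspace containing $W_X+\fz'$, so that $\Lambda\subset T_X\Hor$. Let $\psi_s$ be a local flow on $\Hor$ tangent to the characteristic leaves. Let $g_s$ be a smooth curve in $G$ with $g_0=1$ and $g_sX=\psi_s(X)$. Then $d\psi_s(\Lambda)=g_s\Lambda$ for small $s$.
\end{propn}
\begin{proof}
Put $\Lambda_s=g_s^{-1}d\psi_s(\Lambda)$. The flow preserves $W$, the form $\omega|_{\Hor}$ and each $P|_{\Hor}$. So $\Lambda_s$ is Lagrangian and contains $g_s^{-1}W_{g_sX}$. Moreover $d\psi_s(P'(X))\equiv g_sP'(X)$ modulo $W_{g_sX}$, by \eqref{ham}. With \eqref{Wz} and \eqref{bequi} this gives $\fz'\subset\Lambda_s$. Thus $F_{\Lambda_s}$ is defined.

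\smallskip
\noindent\emph{Step 1: $F_{\Lambda_s}(t,a)=F_\Lambda(t,a)$ for $a\in\fb$.}
Put $\phi_s(t)=F_{\Lambda_s}(t,tX)$. By (F2), the geodesics with initial vectors $\psi_s(X)$ have the same singular times. At a regular time $t$, project $d\psi_s(\Lambda)$ to a local quotient near the point reached at time $t$. Since the geodesic flow preserves the characteristic foliation, the resulting space of Jacobi fields is locally independent of $s$. Since $d\psi_s(\Lambda)$ contains all holonomy fields, $\phi_s(t)=0$ exactly when a non-zero projected field vanishes at $t$. So the regular zeros of $\phi_s$ do not depend on $s$.

By (b) and (F1), all zeros of all $\phi_s$ therefore lie in one closed discrete set. By Rouch\'e's theorem, their multiplicities do not depend on $s$. The $\phi_s$ have exponential type, so Hadamard's theorem gives $\phi_s=e^{c_0+c_1t}\phi_0$. By (c), as $u\to+\infty$ the function $e^{c_0+ic_1u}$ is asymptotic to the rational function $p_{\Lambda_s}(iu)/p_\Lambda(iu)$. Hence $c_1=0$ and $p_{\Lambda_s}=e^{c_0}p_\Lambda$. Evaluating at $i$ shows that $\phi_s=\phi_0$.

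Now $F_{\Lambda_s}-F_\Lambda=\sum_\lambda q_\lambda(t)e^{2i\lambda(a)}$, with polynomials $q_\lambda$ and with $\lambda$ in the root lattice. It vanishes for $a=tX$. So the sum of the $q_\lambda$ over all $\lambda$ with a given value on $X$ is zero. As $X$ is good, these $\lambda$ agree on $\fb$. This proves Step 1.

\smallskip
\noindent\emph{Step 2: $F_\Lambda(t,a+\zeta)=F_\Lambda(t,a)$ for $a\in\fb$ and $\zeta\in\fa\ominus\fb$.}
By \eqref{flat}, \eqref{Wz} and \eqref{bequi}, for small $\sigma$ the curve $\exp(\sigma\zeta)X$ lies in $\Hor$ and is tangent to the smooth distribution $W\cap\fz$. Choose a local flow $\widetilde\psi_\sigma$ tangent to this distribution and having that curve as an orbit. Put $\widetilde\Lambda=\exp(-\sigma\zeta)\,d\widetilde\psi_\sigma(\Lambda)$. The flow preserves $\mu$, so
\[
d\mu(\widetilde\Lambda)=\Ad(\exp(-\sigma\zeta))\,d\mu(\Lambda)=d\mu(\rho\Lambda).
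\]
Here $\rho$ fixes the $\fz$-valued fields and multiplies $w_j$ by $e^{i\sigma\alpha_j(\zeta)}$ for $j\geq1$. Thus $\widetilde\Lambda+\R e=\rho\Lambda+\R e$.

If $e\in\Lambda$, this gives $\widetilde\Lambda=\rho\Lambda$, and we put $c=0$. Otherwise $\widetilde\Lambda=\{J+l(J)e:J\in\rho\Lambda\}$ for a linear form $l$. Since both spaces are Lagrangian, $l=c\,\omega(\cdot,e)$ for some $c\in\R$. Adding $c\,\omega(J,e)e$ to $J$ replaces $t$ by $t+c$ in its $e$-component. In both cases (a) gives a constant $C$ with
\[
F_{\widetilde\Lambda}(t,a)=C\,F_\Lambda(t+c,a+\sigma\zeta).
\]
By Step 1 the left side equals $F_\Lambda(t,a)$ for $a\in\fb\otimes\C$. Taking $a=iuX$ and letting $u\to\infty$ yields $p_\Lambda(t)=Cp_\Lambda(t+c)$. By (c), $C=1$ and $c=0$. This proves Step 2 for small multiples of $\zeta$, and the general case follows by analyticity.

\smallskip
\noindent\emph{Step 3.}
By \eqref{bequi}, $X$ is also good for the foliation $g_s^{-1}\F$, with the same space $\fb$. So Step 2 applies to $\Lambda_s$ as well. Together with Step 1 it gives $F_{\Lambda_s}=F_\Lambda$ identically. By (d) and continuity, $\Lambda_s=\Lambda$.
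\end{proof}

\begin{propn}\label{constant}
The subspace $\fu_X\subset\fg$ is locally constant for $X\in\Hor^*$.
\end{propn}
\begin{proof}
For $\xi\in\fu_X$ the function $f_\xi|_{\Hor}$ is critical at $X$. Let $Q_\xi$ be its Hessian there. We first show that $Q_\xi=0$ when $X$ is good.

Let $J\in T_X\Hor$. Choose the unit vector $e\in\fb$ so that the $\fz$-component of $J'(0)$ is a multiple of $e$. Then $W_X+\fz'+\R J$ is isotropic, so it lies in a Lagrangian subspace $\Lambda$.

Choose a vertical vector field $V$ near the foot point $x$ of $X$, with $V(x)=\xi(x)$. Put $h(Y)=\langle Y,V\rangle$ for $Y\in TM$. Since $h$ vanishes on $\Hor$, its Hamiltonian flow $\psi_s$ preserves $\Hor$ and is tangent there to the characteristic leaves. Its velocity at $X$ is the holonomy field with initial value $\xi(x)$, namely $\xi_X$. So $X$ is a critical point of $h-f_\xi$ on $TM$.

The curve $\psi_s(X)$ lies in the orbit $GX$, so we can choose $g_s$ as in Proposition \ref{rigid} with initial velocity $\xi$. The symplectic maps $g_s^{-1}\psi_s$ fix $X$, and their differentials preserve $\Lambda$. The derivative of these differentials at $s=0$ is the linear Hamiltonian vector field defined by the Hessian of $h-f_\xi$ at $X$. As it preserves the Lagrangian $\Lambda$, this Hessian vanishes on $\Lambda$. Its restriction to $T_X\Hor$ is $-Q_\xi$. Hence $Q_\xi(J,J)=0$, and $Q_\xi=0$.

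Locally on $\Hor^*$ the map $\mu$ has constant rank, so the $\fu_X$ form a smooth bundle. By density, $Q_\xi=0$ everywhere on $\Hor^*$. Let $\xi$ be a local section of this bundle and $J_1$ a vector field on $\Hor^*$. Differentiating $\langle\xi,d\mu(J_1)\rangle=0$ in a direction $J_2$ gives $\langle d\xi(J_2),d\mu(J_1)\rangle=-Q_\xi(J_1,J_2)=0$. So $d\xi$ takes values in $\fu$, and $\fu$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\fu$ be the value of $\fu_X$ on a connected component of $\Hor^*$. This component is a union of characteristic leaves, so it projects onto an open union of leaves $\Omega\subset M$. By Lemma \ref{bounded}, the Killing fields in $\fu$ span $\V$ at every point of $\Omega$. In particular the functions $f_\xi$, $\xi\in\fu$, vanish on $\Hor|_\Omega$. Hence $W_Y=\{\xi_Y:\xi\in\fu\}$ for every $Y\in\Hor|_\Omega$. By (F1), $\fu$ spans the tangent space of the leaf at every point of every horizontal geodesic starting in $\Omega$.

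These geodesics cover $M$. To see this, take a leaf $L\subset\Omega$, a point $x\in L$ and a ball $B_\varepsilon(x)\subset\Omega$. A leaf meeting $\overline L$ is joined to $L$ by a horizontal geodesic of length less than $\varepsilon$. By (F2) it meets $B_\varepsilon(x)$. So $\overline L\subset\Omega$. Since $\overline L$ is a union of leaves, a shortest geodesic from $\overline L$ to any given point is horizontal.

Let $\fl\subset\fg$ be the Lie algebra of Killing fields everywhere tangent to the leaves. We have shown that $\fu\subset\fl$, and that $\fl$ spans the tangent spaces of all leaves. The leaves are therefore the orbits of the connected subgroup with Lie algebra $\fl$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $\F$ be regular and non-trivial, and let $\fl$ be as above. We first show that $\fl$ acts locally freely. Take $X\in\Hor^*$ with foot point $x$, and let $\fk_X$ be the Lie algebra of its stabiliser. Then $\fk_X\subset\fu_X\subset\fl$. Conversely, the isotropy algebra of $\fl$ at any point acts trivially on a local quotient, and hence on the horizontal space. So the isotropy algebra of $\fl$ at $x$ is $\fk_X$.

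It also follows that $E=[\fk_X,T_xM]$ extends to a parallel vertical bundle along $\gamma_X$. The space $\fk_X\cdot W_X\subset W_X$ consists of $E$-valued fields and has dimension $\dim E$. By Lemma \ref{riccati}, $E\subset\fz_X$, so $\fk_X$ acts trivially on $\fz_X^\perp$. Suppose some root vanishes on $X$. By irreducibility we may choose such a root $\beta$ which is not orthogonal to a root $\alpha$ with $\alpha(X)>0$. A rotation associated with $\beta$ then fixes $X$ and moves $\fp_\alpha$, a contradiction. So $X$ is regular in $\fg$ and $\fk_X=0$. Thus $\dim\fl$ is the dimension of the leaves, and no non-zero element of $\fl$ has a zero.

Next, a Killing field $\xi$ has a zero if and only if it is conjugate into $\fk$. The Cartan involution $\iota$ preserves some Cartan subalgebra $\mathfrak{t}$ and a Weyl chamber in it, with $\dim(\mathfrak{t}\cap\fk)=\rank K$. So $\xi$ is conjugate into $\fk$ if and only if it is conjugate to $\iota\xi$. But $\iota=-1$ on the Cartan subalgebra $\fa$, so $\iota\xi$ is always conjugate to $-\xi$. Thus $\xi$ has a zero exactly when it is conjugate to $-\xi$.

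In particular $\fl$ contains no copy of $\mathfrak{su}(2)$, so it is abelian. After conjugation it lies in $\mathfrak{t}$ and meets $\fk$ trivially, which gives the dimension bound. Conversely, a subalgebra as in the statement acts locally freely by isometries, so its orbits form a non-trivial Riemannian foliation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{at} M.M. Alexandrino and D. T\"oben, \emph{Equifocality of a singular Riemannian foliation}, Proc. Amer. Math. Soc. \textbf{136} (2008), 3271--3280.

\bibitem{ct} F.C. Caramello Jr. and D. T\"oben, \emph{Positively curved Killing foliations via deformations}, Trans. Amer. Math. Soc. \textbf{372} (2019), 8131--8158; arXiv:1802.08922.

\bibitem{christ} U. Christ, \emph{Homogeneity of equifocal submanifolds}, J. Differential Geom. \textbf{62} (2002), 1--15.

\bibitem{gg} D. Gromoll and K. Grove, \emph{The low-dimensional metric foliations of Euclidean spheres}, J. Differential Geom. \textbf{28} (1988), 143--156.

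\bibitem{gw} D. Gromoll and G. Walschap, \emph{Metric foliations and curvature}, Progress in Mathematics 268, Birkh\"auser, 2009.

\bibitem{grove} K. Grove, \emph{Geometry of, and via, symmetries}, in: Conformal, Riemannian and Lagrangian geometry, Univ. Lecture Ser. 27, Amer. Math. Soc., 2002, 31--53.

\bibitem{helgason} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{ks} M. Kerin and K. Shankar, \emph{Riemannian submersions from simple, compact Lie groups}, M\"unster J. Math. \textbf{5} (2012), 25--40; arXiv:0910.4344.

\bibitem{lmr} S. Lin, R.A.E. Mendes and M. Radeschi, \emph{Manifold submetries from compact homogeneous spaces}, arXiv:2512.16606.

\bibitem{lytchak} A. Lytchak, \emph{Polar foliations of symmetric spaces}, Geom. Funct. Anal. \textbf{24} (2014), 1298--1315.

\bibitem{lt} A. Lytchak and G. Thorbergsson, \emph{Curvature explosion in quotients and applications}, J. Differential Geom. \textbf{85} (2010), 117--139; arXiv:0709.2607.

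\bibitem{lw} A. Lytchak and B. Wilking, \emph{Riemannian foliations of spheres}, Geom. Topol. \textbf{20} (2016), 1257--1274.

\bibitem{mn} T. Murphy and P.-A. Nagy, \emph{Complex Riemannian foliations of open K\"ahler manifolds}, Trans. Amer. Math. Soc. \textbf{371} (2019), 4895--4910; arXiv:1512.04390.

\bibitem{radeschi} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\bibitem{rsw} M. Radeschi, L. Scoffone and M. Wiemeler, \emph{Riemannian foliations on homotopy CROSSes}, arXiv:2602.16491.

\bibitem{speranca} L.D. Speran\c{c}a, \emph{Totally geodesic Riemannian foliations on compact Lie groups}, arXiv:1703.09577.

\bibitem{tapp} K. Tapp, \emph{Flats in Riemannian submersions from Lie groups}, Asian J. Math. \textbf{13} (2009), 459--464.

\bibitem{wilking} B. Wilking, \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. \textbf{144} (2001), 281--295.

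\end{thebibliography}

\end{document}
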